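\documentclass[reqno,11pt,a4paper]{amsart}

\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}
\usepackage[text={33pc,605pt},centering]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{assumption}[theorem]{Assumption}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\bbN}{\mathbb N}
\newcommand{\bbR}{\mathbb R}
\newcommand{\bbZ}{\mathbb Z}
\newcommand{\cF}{\mathcal F}
\newcommand{\cI}{\mathcal I}
\newcommand{\cL}{\mathcal L}
\newcommand{\om}{\omega}
\newcommand{\Om}{\Omega}
\newcommand{\si}{\sigma}
\newcommand{\Si}{\Sigma}
\newcommand{\ve}{\varepsilon}
\newcommand{\md}{\mathrm d}
\newcommand{\mD}{\mathrm D}
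\newcommand{\prob}{\mathbb P}
\newcommand{\mean}{\mathbb E}
\newcommand{\Prob}{\mathrm P}
\newcommand{\bP}{\mathbf P}
\newcommand{\bE}{\mathbf E}
\newcommand{\ind}{\mathbf 1}
\newcommand{\Norm}[2]{\lVert #1\rVert_{#2}}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[Quenched CLT for the dynamic RCM under first moments]
{A short proof of the quenched invariance principle for time-dependent ergodic conductances}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We consider the variable speed random walk on $\bbZ^d$ among time-dependent conductances that are stationary and ergodic under space-time shifts. Andres, Chiarini, Deuschel and Slowik obtained a quenched invariance principle for this walk by Moser iteration, under moment conditions that depend on the dimension. We give a short proof that uses no regularity theory and needs only the first moments of the conductances and of their inverses. The corrector is estimated on a set of good points, and the excursions of the walk away from this set are controlled by time reversal and Kac's formula.
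\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

In the random conductance model (RCM) a particle crosses each edge of $\bbZ^d$ at a random rate, which is the same in both directions. A basic question is whether its rescaled path converges to Brownian motion in almost every environment. For static ergodic conductances with a finite first moment, convergence in probability with respect to the environment has been known since \cite{KV86, DFGW89}. The almost sure statement is harder. For degenerate ergodic conductances in high dimensions it has been reached through elliptic regularity theory \cite{ADS15, BS20}.

For time-dependent conductances, Andres \cite{An14} treated uniformly elliptic mixing environments. Andres, Chiarini, Deuschel and Slowik \cite{ACDS18} then covered all space-time ergodic environments with sufficiently many moments, by running a parabolic Moser iteration for the corrector. In this paper we prove their theorem by a much shorter argument, in which the iteration is replaced by a second moment bound for one excursion of the walk. The higher moments turn out to be unnecessary.

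\subsection{The setting}
Let $d\ge1$, let $E_d$ be the set of non-oriented nearest neighbour edges of $\bbZ^d$, and let $e_1,\dots,e_d$ be the standard basis. An environment is an element $\om=\{\om_t(e)\}$ of $\Om:=(0,\infty)^{\bbR\times E_d}$. We write $\om_t(x,y)=\om_t(y,x)$ for the conductance of the edge $\{x,y\}$ at time $t$. The group $\bbR\times\bbZ^d$ acts on $\Om$ by
\[
  (\tau_{s,z}\om)_t(x,y):=\om_{t+s}(x+z,y+z).
\]
Let $\cF$ be a $\si$-algebra for which the coordinates are measurable, and let $\prob$ be a probability measure on $(\Om,\cF)$ with expectation $\mean$.

\begin{assumption}\label{ass:P}
\leavevmode
\begin{enumerate}[(i)]
\item Both $\om_0(e)$ and $\om_0(e)^{-1}$ are integrable for every $e\in E_d$.
\item Every $\tau_{t,x}$ preserves $\prob$, and an event that is invariant up to null sets under each $\tau_{t,x}$ has probability $0$ or $1$.
\item The map $(\om,t,x)\mapsto\tau_{t,x}\om$ is jointly measurable.
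\end{enumerate}
\end{assumption}

By Fubini's theorem the functions $t\mapsto\om_t(e)$ are $\prob$-a.s.\ locally integrable. For such $\om$, let $\Prob^\om$ be the law of the Markov chain $X$ that starts from the origin at time $0$ and has the time-dependent generator
\[
  \cL^\om_t u(x)=\sum_{y\sim x}\om_t(x,y)\big(u(y)-u(x)\big).
\]
We check in Lemma~\ref{lem:env} that $X$ does not explode.

\subsection{Main result}
\begin{definition}
Put $X^{(n)}_t:=\frac1nX_{n^2t}$. The \emph{quenched functional central limit theorem} (QFCLT) holds with covariance matrix $\Si^2$ if, for $\prob$-a.e.\ $\om$ and every $T>0$, the law of $X^{(n)}$ under $\Prob^\om$ converges weakly on the Skorohod space $D([0,T],\bbR^d)$ to that of a Brownian motion with covariance matrix $\Si^2$.
\end{definition}

\begin{theorem}\label{thm:main}
Under Assumption~\ref{ass:P} the QFCLT holds for $X$, and the matrix $\Si^2$ is deterministic and non-degenerate.
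\end{theorem}

\begin{remark}
The main theorem of \cite{ACDS18} (Theorem~1.7 there) has the same conclusion. Its hypotheses are $d\ge2$, Assumption~\ref{ass:P}, and in addition almost sure bounds on averaged space-time $L^{p,p'}$-norms of $\om$ and $L^{q,q'}$-norms of $1/\om$, where
\[
  \frac1p\cdot\frac{p'}{p'-1}\cdot\frac{q'+1}{q'}+\frac1q<\frac2d .
\]
It is therefore contained in Theorem~\ref{thm:main}.
\end{remark}

Under first moments alone, Biskup proved the QFCLT for static conductances in $d\le2$ \cite{Bi11} and for dynamic conductances in $d=1$ \cite{Bi19}. The case of general $d$ is described as unsettled in \cite{Bi19}, and we know of no earlier proof, even for static conductances. In the static case with $d\ge3$, the conditions $\om(e)\in L^p$ and $\om(e)^{-1}\in L^q$ were shown to suffice when $1/p+1/q<2/d$ in \cite{ADS15}, and when $1/p+1/q<2/(d-1)$ in \cite{BS20}. Moments of all orders below one are not enough \cite{BBT16}.

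Biskup and Rodriguez \cite{BR18} adapted the Moser iteration of \cite{ACDS18} to bounded dynamic conductances that may vanish, a case we do not treat. For diffusions in a periodic potential, Ba and Mathieu \cite{BM15} proved an invariance principle under mere local integrability, using a weighted Sobolev inequality and a time change.

\subsection{The method}
As usual we write $X_t=M_t+\chi(\om,t,X_t)$, where $M$ is a martingale and $\chi$ is the corrector. The difficulty is to show that the second term is negligible. In \cite{ACDS18, ADS15, BS20, BR18} this is done by bounding $\chi$ at \emph{every} point of a large box. Such a bound can fail under first moments \cite{BCKW21}, and we do not prove one. We use two observations instead.

First, $\chi$ is sublinear on average, and by Egorov's theorem this holds uniformly on a set $G$ of environments of probability close to one. Call $(k,x)$ \emph{good} if $\tau_{k,x}\om\in G$. If both $(0,0)$ and $(k,x)$ are good, then the values of $\chi$ at these points are close to its averages over two overlapping boxes, and hence to each other. So $\chi$ is sublinear on the good points.

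Second, the largest displacement of the walk between two successive visits to good points has a finite second moment. Indeed, $2X$ is the sum of a forward and a backward martingale. The end of the excursion is a stopping time for the first, and its beginning is a stopping time for the second. Doob's inequality and Kac's formula then bound both in terms of $\mean[\om_0(e)]$. By the Borel--Cantelli lemma, an excursion that starts at time $k$ has size $o(\sqrt k)$ almost surely. This almost sure statement under the averaged law is automatically a quenched one.

The ingredients are classical, and what we add is their combination. The forward-backward decomposition is due to Lyons and Zheng \cite{LZ88}; see also \cite{DFGW89} for time reversal in the RCM. Kac's formula is from \cite{Ka47}. Observing the walk only on good sites is a familiar device for i.i.d.\ conductances \cite{BP07, Ma08}, where it is combined with heat kernel bounds. The comparison of two points through overlapping boxes is modelled on pointwise inequalities for Sobolev functions \cite{Ha96}. The corrector and its sublinearity on average are already in \cite{ACDS18}. We reprove both in shorter form, keeping the plan of that paper: a regularised equation as in \cite{FK99}, then a Poincar\'e inequality and a dyadic summation as in \cite{BFO18}. Apart from textbook facts, we quote only ergodic theorems and the martingale central limit theorem.

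Section~\ref{sec:corr} contains the construction of the corrector, and Section~\ref{sec:sublin} its sublinearity on good points. In Section~\ref{sec:qfclt} we deduce Theorem~\ref{thm:main} from the excursion estimate, which is proved in Section~\ref{sec:exc}. Assumption~\ref{ass:P} is in force throughout. The letter $c$ stands for constants that depend only on $d$.

\section{Harmonic coordinates and the corrector}\label{sec:corr}

\subsection{Notation and preliminaries}
For functions $u$ and vector fields $h$ on $\bbZ^d$, set
\[
  \nabla_iu(x):=u(x+e_i)-u(x),\qquad
  \nabla^*h(x):=\sum_{i=1}^d\big(h_i(x-e_i)-h_i(x)\big).
\]
The corresponding operators on $\Om$ are $\mD_if:=f\circ\tau_{0,e_i}-f$ and $\mD^*g:=\sum_i(g_i\circ\tau_{0,-e_i}-g_i)$. They are adjoint to each other in $L^2(\prob)$. For a function $f$ on $\Om$ we write $\hat f(t,x):=f(\tau_{t,x}\om)$. If $f\in L^1(\prob)$, then $\hat f$ is a.s.\ locally integrable. Let $a$ be the diagonal matrix with entries $a_i(\om):=\om_0(0,e_i)$, so that $\cL^\om_tu=-\nabla^*(\hat a(t,\cdot)\nabla u)$.

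The maps $f\mapsto f\circ\tau_{t,0}$ form a strongly continuous unitary group on $L^2(\prob)$, see \cite[Section~7.1]{JKO94}. Its generator $\mD_0$ is skew-adjoint. In particular, $\mean[f\,\mD_0f]=0$ on its domain, and $(\lambda-\mD_0)^{-1}$ has norm at most $1/\lambda$ for $\lambda>0$.

For $n\in\bbN=\{1,2,\dots\}$ let $B(n):=[-n,n]^d\cap\bbZ^d$ and $Q(n):=[0,n^2]\times B(n)$, and put
\[
  \Norm{u}{Q(n)}:=\frac1{n^2|B(n)|}\int_0^{n^2}\sum_{x\in B(n)}|u(t,x)|\,\md t .
\]
Let $\cI$ be the $\si$-algebra of events that are a.s.\ invariant under the space shifts. For $f\in L^1(\prob)$, the pointwise and mean ergodic theorems \cite[Chapter~6]{Kr85} state that
\begin{align}
  \Norm{\hat f}{Q(n)}&\underset{n\to\infty}{\longrightarrow}\mean\big[|f|\big]
  &&\prob\text{-a.s.},\label{eq:erg}\\
  A_rf:=\frac1{|B(r)|}\sum_{y\in B(r)}f\circ\tau_{0,y}
  &\underset{r\to\infty}{\longrightarrow}\mean[f\mid\cI]
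  &&\text{in }L^1(\prob).\label{eq:meanerg}
\end{align}

\subsection{Construction of the corrector}
\begin{theorem}\label{thm:corr}
There is a measurable function $\chi\colon\Om\times\bbR\times\bbZ^d\to\bbR^d$, locally absolutely continuous in time and with $\chi(\om,0,0)=0$, such that $\chi$ and $\Phi(\om,t,x):=x-\chi(\om,t,x)$ have the following properties.
\begin{enumerate}[(i)]
\item For each $t\in\bbR$, $\prob$-a.s.,
\begin{equation}\label{eq:cocycle}
  \chi(\om,t+s,x+y)=\chi(\om,t,x)+\chi(\tau_{t,x}\om,s,y)
  \qquad\forall\,s\in\bbR,\ x,y\in\bbZ^d.
\end{equation}
\item $\prob$-a.s., $\partial_t\Phi+\cL^\om_t\Phi=0$ on $\bbZ^d$ for almost every $t$.
\item For every $x$ we have $\chi(\cdot,0,x)\in L^1(\prob)$ and $\mean[\chi(\cdot,0,x)\mid\cI]=0$. Moreover, $\mean[\om_0(0,z)|\Phi(\om,0,z)|^2]<\infty$ for $|z|=1$.
\end{enumerate}
\end{theorem}

By Fubini's theorem, for $\prob$-a.e.\ $\om$ the identity \eqref{eq:cocycle} holds for almost every $t$ and for every integer $t$. We use it only for these $t$.

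\begin{proof}
We construct the $j$-th component. For $k\in\bbN$ let $a^k$ be the diagonal matrix with entries $a_i\wedge k$, and consider the equation
\begin{equation}\label{eq:reg}
  \mD_0u_k=k^{-1}u_k+\mD^*\big(a^k(\mD u_k-e_j)\big)\qquad\text{in }L^2(\prob).
\end{equation}
The operator $S:=\mD^*a^k\mD$ is bounded, symmetric and non-negative. If $b$ is its norm, then $\|b-S\|\le b$, so
\[
  u\longmapsto(k^{-1}+b-\mD_0)^{-1}\big((b-S)u+\mD^*(a^ke_j)\big)
\]
is a strict contraction. Its fixed point $u_k$ solves \eqref{eq:reg}. Testing \eqref{eq:reg} with $u_k$ and using Young's inequality gives
\begin{equation}\label{eq:energy}
  2k^{-1}\,\mean[u_k^2]+\mean\big[\mD u_k\cdot a^k\mD u_k\big]\le\mean[a_j].
\end{equation}
Hence, along a subsequence, $(a^k)^{1/2}\mD u_k$ has a weak limit in $L^2(\prob)$, which we write as $a^{1/2}\psi$. By Assumption~\ref{ass:P}(i) and dominated convergence, $(a^k)^{\pm1/2}\to a^{\pm1/2}$ strongly in $L^2(\prob)$. Also $k^{-1}u_k\to0$ in $L^2(\prob)$ by \eqref{eq:energy}. Therefore, weakly in $L^1(\prob)$,
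\[
  \mD u_k\rightharpoonup\psi,\qquad
  a^k(\mD u_k-e_j)\rightharpoonup g:=a(\psi-e_j),\qquad
  \mD_0u_k\rightharpoonup\mD^*g .
\]

The difference $u_k\circ\tau_{0,x}-u_k$ is a finite sum of shifts of the functions $\pm\mD_iu_k$. So it has a weak limit $\Psi_x$ in $L^1(\prob)$, with $\Psi_0=0$ and $\Psi_{e_i}=\psi_i$. Since bounded operators on $L^1(\prob)$ are weakly continuous, for each $(t,x)$ we obtain
\begin{align*}
  u_k\circ\tau_{t,x}-u_k
  &=u_k\circ\tau_{0,x}-u_k+\int_0^t(\mD_0u_k)\circ\tau_{s,x}\,\md s\\
  &\rightharpoonup\Psi_x+\int_0^t(\mD^*g)\circ\tau_{s,x}\,\md s=:\chi^j(\cdot,t,x).
\end{align*}
On the null set where one of the last integrands is not locally integrable, we put $\chi^j:=0$.

The functions $u_k\circ\tau_{t,x}-u_k$ satisfy \eqref{eq:cocycle}. Hence so does their weak limit, a.s.\ for fixed $t,s,x,y$, and continuity in $s$ gives (i). From (i) and the definition of $\chi^j$ we get, a.s.\ for almost every $t$,
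\begin{equation}\label{eq:flux}
  \nabla\chi^j=\hat\psi,\qquad\partial_t\chi^j=\nabla^*\hat g .
\end{equation}
Thus $\cL^\om_t\Phi^j=-\nabla^*(\hat a(e_j-\hat\psi))=\nabla^*\hat g=-\partial_t\Phi^j$, which is (ii). Conditioning on $\cI$ annihilates $u_k\circ\tau_{0,x}-u_k$, and therefore also $\Psi_x$. The last claim in (iii) holds for $z=e_i$ because $a^{1/2}(e_j-\psi)\in L^2(\prob)$. For $z=-e_i$ it follows from $\Phi(\om,0,-e_i)=-\Phi(\tau_{0,-e_i}\om,0,e_i)$ and stationarity.
\end{proof}

\section{Sublinearity of the corrector on good points}\label{sec:sublin}

The following is the only pointwise information on $\chi$ that we need.

\begin{prop}\label{prop:good}
For every $\delta>0$ there is $G\in\cF$ with $\prob[G]\ge1-\delta$ and the following property. For all $\om\in G$ and $\ve>0$ there is $K<\infty$ such that
\[
  |\chi(\om,k,x)|\le K+\ve\big(\sqrt k+|x|\big)
\]
whenever $(k,x)\in\bbN_0\times\bbZ^d$ and $\tau_{k,x}\om\in G$.
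\end{prop}

We derive it from sublinearity on average.

\begin{prop}\label{prop:l1}
For $\prob$-a.e.\ $\om$, $\lim_{n\to\infty}\frac1n\Norm{\chi(\om,\cdot,\cdot)}{Q(n)}=0$.
\end{prop}

This in turn rests on a deterministic lemma.

\begin{lemma}\label{lem:poincare}
Let $u\colon\bbR\times\bbZ^d\to\bbR$ be locally absolutely continuous in time, and suppose that $\partial_tu=\nabla^*h$ for a locally integrable vector field $h$. Put $\ell_n:=\Norm{\nabla u}{Q(n)}+\Norm{h}{Q(n)}$. Then
\[
  \limsup_{n\to\infty}\frac1n\Norm{u}{Q(n)}\le c\,\limsup_{n\to\infty}\ell_n .
\]
\end{lemma}

\begin{proof}
Let $w$ be the probability weight on $\bbZ^d$ proportional to $(n-|x|_\infty)_+$. Both $w$ and $\nabla w$ vanish outside $B(n)$, and $w\le cn^{-d}$, $|\nabla w|\le cn^{-d-1}$. Set $m_n(t):=\sum_xw(x)u(t,x)$. Join any two points of $B(n)$ by changing one coordinate after the other. Each edge is used by at most $(2n+1)|B(n)|$ pairs, so
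\[
  \sum_{x\in B(n)}|u(t,x)-m_n(t)|
  \le\frac c{|B(n)|}\sum_{x,y\in B(n)}|u(t,x)-u(t,y)|
  \le cn\sum_{x\in B(n)}|\nabla u(t,x)|.
\]
Summation by parts gives $m_n'(t)=\sum_x\nabla w(x)\cdot h(t,x)$, whence $|m_n(t)-m_n(0)|\le cn\Norm{h}{Q(n)}$ for $0\le t\le n^2$. Together these bounds yield
\[
  \Norm{u-m_n(0)}{Q(n)}\le cn\,\ell_n .
\]
Since $\Norm{\cdot}{Q(n)}\le2^{d+2}\Norm{\cdot}{Q(n')}$ for $n\le n'\le2n$, it follows that $|m_{2n}(0)-m_n(0)|\le cn(\ell_n+\ell_{2n})$. Summing over dyadic scales, we find
\[
  \Norm{u}{Q(2^k)}\le|m_1(0)|+c\sum_{i=0}^k2^i\,\ell_{2^i}.
\]
This proves the claim along powers of two, and the same comparison of norms extends it to all $n$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:l1}]
Fix $j$, let $\psi,g\in L^1(\prob)$ be as in \eqref{eq:flux}, and put $\bar g:=\mean[g\mid\cI]$. For $r\in\bbN$ define
\[
  u(t,x):=\frac1{|B(r)|}\sum_{y\in B(r)}\chi^j(\om,t,x+y),\qquad
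  f:=\frac1{|B(r)|}\sum_{y\in B(r)}\chi^j(\cdot,0,y)\in L^1(\prob).
\]
By \eqref{eq:cocycle}, \eqref{eq:flux} and $\mD^*\bar g=0$, a.s.\ for almost every $t$,
\[
  \chi^j=u-\hat f,\qquad
  \nabla u=\widehat{A_r\psi},\qquad
  \partial_tu=\nabla^*\hat h\quad\text{with }h:=A_rg-\bar g .
\]
Lemma~\ref{lem:poincare} and \eqref{eq:erg} now show that, $\prob$-a.s.,
\[
  \limsup_{n\to\infty}\frac1n\Norm{\chi^j}{Q(n)}
  \le c\,\mean\big[|A_r\psi|+|A_rg-\bar g|\big].
\]
As $\mean[\psi\mid\cI]=0$, the right-hand side tends to zero as $r\to\infty$ by \eqref{eq:meanerg}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:good}]
By Proposition~\ref{prop:l1} and Egorov's theorem there is a set $G$ with $\prob[G]\ge1-\delta$ such that
\[
  \ve_n:=\sup_{\om\in G}\frac1n\Norm{\chi(\om,\cdot,\cdot)}{Q(n)}
  \underset{n\to\infty}{\longrightarrow}0 .
\]
Removing a null set, we may assume that \eqref{eq:cocycle} holds on $G$ for all integers $t$. Suppose that $\om$ and $\tau_{k,x}\om$ belong to $G$, with $(k,x)\ne(0,0)$, and let $n:=\lceil\sqrt k+|x|\rceil$. We have
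\[
  \chi(\om,k,x)=\chi(\om,k+s,x+y)-\chi(\tau_{k,x}\om,s,y).
\]
Average this over $(s,y)\in Q(n)$. Since $(k,x)+Q(n)\subset Q(2n)$, we get $|\chi(\om,k,x)|\le c\,(\ve_{2n}+\ve_n)\,n$. This is at most $\ve(\sqrt k+|x|)$ for all but finitely many $(k,x)$.
\end{proof}

\section{The quenched invariance principle}\label{sec:qfclt}

We first extend the walk to negative times. Under $\Prob^\om$, let $(X_{-t})_{t\ge0}$ be a second walk from the origin, independent of $(X_t)_{t\ge0}$, with jump rates $\om_{-t}(x,y)$ at time $t$. Each walk is run up to its possible explosion time, and $t\mapsto X_t$ is taken right-continuous on $\bbR$. Let $\bP(\md\om,\md X):=\prob(\md\om)\,\Prob^\om(\md X)$, with expectation $\bE$, and define
\[
  \eta_t:=\tau_{t,X_t}\om,\qquad
  \theta_r(\om,X):=(\eta_r,\,X_{r+\cdot}-X_r),\qquad
  \mu(\om):=\sum_{|z|=1}\om_0(0,z).
\]
Thus $\eta_0=\om$, and $\mu(\eta_t)$ is the total jump rate at time $t$.

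\begin{lemma}\label{lem:env}
$\bP$-a.s.\ there is no explosion in either direction of time. The shifts $\theta_r$, $r\in\bbR$, preserve $\bP$. For every $f\in L^1(\prob)$,
\begin{equation}\label{eq:birkhoff}
  \lim_{t\to\infty}\frac1t\int_0^tf(\eta_s)\,\md s=\mean[f]\qquad\bP\text{-a.s.}
\end{equation}
\end{lemma}

\begin{proof}
For a compact interval $I$, define a measure on the nearest neighbour paths $\gamma\colon I\to\bbZ^d$ with finitely many jumps, at times $t_1<\dots<t_m$, by
\[
  W^\om_I(\md\gamma):=\exp\Big(-\int_I\hat\mu(t,\gamma_t)\,\md t\Big)
  \prod_{i=1}^m\om_{t_i}(\gamma_{t_i-},\gamma_{t_i})\,\md t_i .
\]
Here $m$ and the sequence of visited sites carry the counting measure. Suppose that $0\in I$, and let $H_I$ be the event that there is no explosion in $I$. Because the conductances are symmetric, the law of $X|_I$ on $H_I$ is the restriction of $W^\om_I$ to $\{\gamma_0=0\}$. Let $r\in I$, and let $F\ge0$ be a function of the environment and of the path on $I-r$. By the stationarity of $\prob$,
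\begin{align}
  \bE[F\circ\theta_r;\,H_I]
  &=\sum_x\mean\int F(\tau_{r,x}\om,\gamma_{r+\cdot}-x)\,
    \ind_{\{\gamma_0=0,\,\gamma_r=x\}}\,W^\om_I(\md\gamma)\notag\\
  &=\sum_x\mean\int F(\om,\gamma)\,
    \ind_{\{\gamma_{-r}=-x,\,\gamma_0=0\}}\,W^\om_{I-r}(\md\gamma)
  =\bE[F;\,H_{I-r}].\label{eq:shift}
\end{align}
Taking $F=\mu(\om)$, we see that the expected number of jumps in $[0,T]$ is
\[
  \int_0^T\bE\big[\mu(\eta_r);\,H_{[0,r]}\big]\,\md r\le T\,\mean[\mu]<\infty .
\]
The same holds for $[-T,0]$. So there is no explosion, and \eqref{eq:shift} says that $\theta_r$ preserves $\bP$.

For \eqref{eq:birkhoff} we use Hopf's argument. By Birkhoff's theorem, the forward and the backward time averages of $f(\eta_s)$ converge a.s.\ to the same $\theta$-invariant limit $Z$, and $\bE[Z]=\mean[f]$. The two halves of the walk are independent under $\Prob^\om$. Hence $Z$ is independent of itself under $\Prob^\om$, that is, $Z=\zeta(\om)$ a.s.\ for some function $\zeta$. Invariance gives $\zeta(\tau_{t,X_t}\om)=\zeta(\om)$ a.s. Since $\Prob^\om[X_t=x]>0$ for all $t\ne0$ and all $x$, we get $\zeta\circ\tau_{t,x}=\zeta$ a.s.\ for these $(t,x)$, and by composition for all $(t,x)$. Thus $\zeta$ is constant.
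\end{proof}

Recall Dynkin's formula. If $u$ is locally absolutely continuous in time, then
\begin{equation}\label{eq:dynkin}
  u(t,X_t)-u(0,0)-\int_0^t(\partial_su+\cL^\om_su)(s,X_s)\,\md s,\qquad t\ge0,
\end{equation}
is the compensated sum of the jumps of $u(t,X_t)$. It is a locally square integrable $\Prob^\om$-martingale, as one sees by stopping at the exit times of finite sets. Its predictable quadratic variation is
$\int_0^t\sum_{y\sim X_s}\om_s(X_s,y)(u(s,y)-u(s,X_s))^2\,\md s$.

For $t\ge0$ we decompose $X_t=M_t+Y_t$, where
\[
  M_t:=\Phi(\om,t,X_t),\qquad Y_t:=\chi(\om,t,X_t).
\]
By Theorem~\ref{thm:corr} and \eqref{eq:dynkin}, for $\prob$-a.e.\ $\om$ the process $M$ is a locally square integrable martingale with
\begin{equation}\label{eq:bracket}
  \langle M^i,M^j\rangle_t=\int_0^t\Gamma_{ij}(\eta_s)\,\md s,\qquad
  \Gamma_{ij}(\om):=\sum_{|z|=1}\om_0(0,z)\,\Phi^i(\om,0,z)\,\Phi^j(\om,0,z),
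\end{equation}
and $\Gamma\in L^1(\prob)$.

\begin{prop}\label{prop:mart}
For $\prob$-a.e.\ $\om$, the processes $M^{(n)}_t:=\frac1nM_{n^2t}$ converge in law under $\Prob^\om$ to a Brownian motion with covariance matrix $\Si^2:=\mean[\Gamma]$. This matrix is non-degenerate.
\end{prop}

\begin{proof}
We use the martingale central limit theorem, see \cite[Theorem~5.1(a)]{He82} and \cite[Section~VIII.3]{JS03}. It states that locally square integrable martingales $M^{(n)}$ started at $0$ have this limit in the Skorohod topology if, for all $t,\ve>0$, the following two convergences hold in probability: the predictable covariation matrix at time $t$ tends to $t\Si^2$, and the compensator of $\sum_{s\le t}|\Delta M^{(n)}_s|^2\ind_{\{|\Delta M^{(n)}_s|>\ve\}}$ tends to $0$.

The first condition follows from \eqref{eq:bracket} and \eqref{eq:birkhoff}. The compensator in the second equals $n^{-2}\int_0^{n^2t}f_{\ve n}(\eta_s)\,\md s$, where
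\[
  f_L(\om):=\sum_{|z|=1}\om_0(0,z)\,|\Phi(\om,0,z)|^2\,\ind_{\{|\Phi(\om,0,z)|>L\}} .
\]
By \eqref{eq:birkhoff} its upper limit is a.s.\ at most $t\,\mean[f_L]$ for every $L\in\bbN$, and is therefore $0$.

Finally, $\mean[v\cdot\Phi(\cdot,0,e_i)]=v_i$ for $v\in\bbR^d$ by Theorem~\ref{thm:corr}(iii). The Cauchy--Schwarz inequality gives $v_i^2\le\mean[a_i^{-1}]\;v\cdot\Si^2v$ for every $i$, so $\Si^2$ is non-degenerate.
\end{proof}

It remains to show that $Y$ is negligible. For $G\in\cF$ define the return time and the size of the excursion by
\[
  \si:=\inf\{k\in\bbN:\eta_k\in G\},\qquad
  R:=\ind_{\{\eta_0\in G\}}\sup_{0\le t\le\si}|Y_t| .
\]
The next estimate takes the place of the maximal inequality in \cite{ACDS18}. Its proof is given in Section~\ref{sec:exc}.

\begin{prop}\label{prop:exc}
For every $G\in\cF$ we have $\bE[R^2]<\infty$.
\end{prop}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
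Write $X^*_t:=\sup_{0\le s\le t}|X_s|$, and define $M^*_t$ and $Y^*_t$ in the same way. Fix $\delta>0$ and $\ve\in(0,1/4]$, and let $G$ be the set from Proposition~\ref{prop:good}. By Lemma~\ref{lem:env} and Proposition~\ref{prop:exc},
\[
  \sum_{k\ge1}\bP\big[R\circ\theta_k>\ve\sqrt k\big]
  =\sum_{k\ge1}\bP\big[R^2>\ve^2k\big]\le\ve^{-2}\,\bE[R^2]<\infty .
\]
So $\bP$-a.s.\ there is $K'<\infty$ such that $R\circ\theta_k\le K'+\ve\sqrt k$ for all $k\in\bbN_0$.

Let $\om\in G$ and $t\ge0$, and let $k$ be the largest integer in $[0,t]$ with $\eta_k\in G$. Then $t-k<\si\circ\theta_k$, and $Y_t=Y_k+Y_{t-k}\circ\theta_k$ by \eqref{eq:cocycle}. Since $(k,X_k)$ is a good point, Proposition~\ref{prop:good} gives
\[
  |Y_t|\le|\chi(\om,k,X_k)|+R\circ\theta_k\le K+K'+2\ve\big(\sqrt t+X^*_t\big).
\]
The right-hand side increases in $t$, so it also bounds $Y^*_t$. As in \cite{Bi19}, we insert $X^*_t\le M^*_t+Y^*_t$ and absorb the last term, which yields
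\[
  Y^*_t\le2(K+K')+4\ve\big(\sqrt t+M^*_t\big)\qquad\forall\,t\ge0 .
\]
Letting $\ve$ and then $\delta$ tend to zero along sequences, we conclude that
\[
  \lim_{t\to\infty}\frac{Y^*_t}{\sqrt t+M^*_t}=0\qquad\bP\text{-a.s.}
\]
By Fubini's theorem this holds $\Prob^\om$-a.s.\ for $\prob$-a.e.\ $\om$. For every $T>0$, the sequence $\frac1nM^*_{n^2T}$ is tight under $\Prob^\om$ by Proposition~\ref{prop:mart}. Hence
\[
  \sup_{0\le t\le T}\big|X^{(n)}_t-M^{(n)}_t\big|=\frac1n\,Y^*_{n^2T}
  \underset{n\to\infty}{\longrightarrow}0\qquad\text{in }\Prob^\om\text{-probability},
\]
and the theorem follows from Proposition~\ref{prop:mart}.
\end{proof}

\section{Excursion estimate via time reversal}\label{sec:exc}

Fix $G\in\cF$. Along with $\si$ we consider the backward return time $\check\si:=\inf\{k\in\bbN:\eta_{-k}\in G\}$. We need Kac's formula in the following form.

\begin{lemma}\label{lem:kac}
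For every measurable $f\colon\Om\to[0,\infty)$,
\[
  \bE\Big[\int_0^\si f(\eta_t)\,\md t;\ \eta_0\in G\Big]\le\mean[f],\qquad
  \bE\Big[\int_0^{\check\si}f(\eta_{-t})\,\md t;\ \eta_0\in G\Big]\le\mean[f].
\]
In particular, $\si$ and $\check\si$ are a.s.\ finite on $\{\eta_0\in G\}$.
\end{lemma}

\begin{proof}
Since $\theta_k$ preserves $\bP$, the first expectation equals
\begin{multline*}
  \sum_{k\ge0}\bE\Big[\int_k^{k+1}f(\eta_t)\,\md t;\
    \eta_0\in G,\ \eta_1,\dots,\eta_k\notin G\Big]\\
  =\sum_{k\ge0}\bE\Big[\int_0^1f(\eta_t)\,\md t;\
    \eta_{-k}\in G,\ \eta_{-k+1},\dots,\eta_0\notin G\Big].
\end{multline*}
The events in the last sum are disjoint, so it is at most $\bE\int_0^1f(\eta_t)\,\md t=\mean[f]$. The second bound is proved in the same way. For the last statement take $f=1$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:exc}]
Let $V(\om):=\sum_{|z|=1}\om_0(0,z)\,z$ be the local drift, and for $t\ge0$ put
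\[
  N_t:=X_t-\int_0^tV(\eta_s)\,\md s,\qquad
  \check N_t:=X_{-t}-\int_{-t}^0V(\eta_s)\,\md s .
\]
Apply \eqref{eq:dynkin} with $u(t,x)=x$ to the forward and to the backward walk. Under $\Prob^\om$, the process $N$ and the right-continuous version of $\check N$ are locally square integrable martingales in the respective filtrations. The traces of their predictable covariations are $\int_0^t\mu(\eta_s)\,\md s$ and $\int_0^t\mu(\eta_{-s})\,\md s$. Almost surely there are no jumps at integer times, so the choice of version does not affect the suprema below.

For fixed $\om$, the time $\si$ is a stopping time for the forward walk and $\check\si$ is one for the backward walk. We apply Doob's $L^2$-inequality under $\Prob^\om$, integrate over $\om\in G$, and use Lemma~\ref{lem:kac}. This gives
\begin{equation}\label{eq:doob}
  \bE\Big[\sup_{t\le\si}|N_t|^2;\ \eta_0\in G\Big]\le4\,\mean[\mu],\qquad
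  \bE\Big[\sup_{t\le\check\si}|\check N_t|^2;\ \eta_0\in G\Big]\le4\,\mean[\mu],
\end{equation}
and likewise, by \eqref{eq:bracket},
\begin{equation}\label{eq:doobM}
  \bE\Big[\sup_{t\le\si}|M_t|^2;\ \eta_0\in G\Big]\le4\tr\Si^2 .
\end{equation}

For $m\in\bbN$ and $0\le t\le m$ we have $\check N_{m-t}\circ\theta_m=X_t-X_m-\int_t^mV(\eta_s)\,\md s$. The drift therefore cancels in the Lyons--Zheng identity
\[
  2X_t=N_t+\big(\check N_{m-t}-\check N_m\big)\circ\theta_m ,
\]
and consequently
\begin{equation}\label{eq:LZ}
  \sup_{0\le t\le m}|X_t|^2\le\frac12\sup_{t\le m}|N_t|^2
  +2\Big(\sup_{t\le m}|\check N_t|^2\Big)\circ\theta_m .
\end{equation}
Seen from its endpoint, a forward excursion is a backward excursion:
\[
  \{\eta_0\in G,\ \si=m\}=\theta_m^{-1}\{\eta_0\in G,\ \check\si=m\}.
\]
Indeed, both sides say that $\eta_0,\eta_m\in G$ and $\eta_1,\dots,\eta_{m-1}\notin G$. Integrate \eqref{eq:LZ} over this event, use that $\theta_m$ preserves $\bP$, and sum over $m$. By \eqref{eq:doob},
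\begin{align*}
  \bE\Big[\sup_{0\le t\le\si}|X_t|^2;\ \eta_0\in G\Big]
  &\le\frac12\,\bE\Big[\sup_{t\le\si}|N_t|^2;\ \eta_0\in G\Big]
   +2\,\bE\Big[\sup_{t\le\check\si}|\check N_t|^2;\ \eta_0\in G\Big]\\
  &\le10\,\mean[\mu].
\end{align*}
Since $Y=X-M$, this and \eqref{eq:doobM} give $\bE[R^2]\le20\,\mean[\mu]+8\tr\Si^2<\infty$.
\end{proof}

\end{document}
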